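\documentclass[leqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\kgot}{\mathfrak{k}}
\newcommand{\hgot}{\mathfrak{h}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\Td}{{\rm Td}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Quantization of singular symplectic quotients,\\
and the intrinsic form of the $[Q,R]=0$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\small\tableofcontents}

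\section{Introduction}

Let $K$ be a compact Lie group acting on a symplectic manifold $(M,\Omega)$
with moment map $\Phi:M\to\kgot^*$. We assume that $Z=\Phi^{-1}(0)$ is compact
and that $X=Z/K$ is non empty and connected. We make no regularity assumption
on the value $0$. By Sjamaar--Lerman \cite{SL}, $X$ is stratified by
symplectic manifolds. It has an open dense stratum $(X_\reg,\omega)$, of
dimension $2n$, and the restrictions to $Z$ of the invariant smooth functions
form a Poisson algebra $C^\infty(X)$. We call the pair $(X,C^\infty(X))$ a
\emph{reduced space}, and $(M,K)$ a \emph{presentation} of it. One reduced
space can have presentations with different groups, even locally. The simplest
example is $\C/\{\pm1\}$, which is also a quotient of $\C^2$ by a circle; many
others are given in \cite{HLS}.

Suppose that $M$ is compact and carries a prequantum line bundle $L$. The
$[Q,R]=0$ principle of Guillemin--Sternberg \cite{GS} predicts that the
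multiplicity $[RR_K(M,L)]^K$ is the dimension of the quantization of $X$. When
$0$ is a regular value, this is a theorem of Meinrenken \cite{Me}; see also
\cite{TZ,Pa}. When $X$ is singular, one must first say what its quantization
is. Meinrenken--Sjamaar \cite{MS} define it as the Riemann--Roch number of a
desingularization built from $M$, and prove $[Q,R]=0$ with this definition.
Paradan--Vergne \cite{PV} localize the index on $Z$, and compute it on a
nearby level of $\Phi$.

Both constructions use the presentation. Meinrenken and Sjamaar point out
\cite[\S1 and \S2.2]{MS} that no elliptic operator on $X$ itself is available,
and they leave open whether two presentations of the same space give the same
Riemann--Roch number. A related question goes back to Sjamaar \cite{Sj}, who
treated K\"ahler manifolds by means of the algebraic structure of $X$: is there
a Riemann--Roch formula in terms of symplectic invariants of $X$?
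Delarue--Ioos--Ramacher \cite{DIR} obtained an explicit formula without
desingularization for the circle group. Its terms are invariants of the action
on $M$.

The aim of this article is to quantize $X$ directly, and to settle these two
questions for all compact groups and arbitrary singularities.

\medskip

Let us describe the results. A reduced space is locally isomorphic to the
quotient of a unitary representation of a compact group, and such a quotient
carries a K\"ahler cone metric. We call a metric on $X_\reg$ \emph{admissible}
if, at each point of $X$, it is asymptotic to the cone metric of some chart of
this kind (Definition \ref{def:adm}). This notion depends only on
$(X,C^\infty(X))$, and admissible metrics exist.

Let $L$ be a prequantum line bundle which descends to a line bundle $L_\reg$
on $X_\reg$. This is automatic if the generic stabilizer in $Z$ is connected,
and it always holds for some power of $L$. Given an admissible metric, let
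$\Delta_k$ be the Friedrichs extension of $k^{-1}\nabla^*\nabla$ acting on
sections of $L_\reg^{k}$. We write
$$
RR_0(M,F):=\big[RR_K(M,F,\Phi^{-1}(0),\Phi)\big]^K
$$
for the invariant part of the Riemann--Roch character localized on $Z$
\cite{Pa,PV}. If $M$ is compact, then $RR_0(M,L^k)=[RR_K(M,L^k)]^K$ for all
$k\geq1$.

\begin{theo}\label{theo:A}
There exist $c>0$ and $\eta_k\to0$ such that, for $k$ large, the spectrum of
$\Delta_k$ is discrete and contained in
$$
[n-\eta_k,n+\eta_k]\ \cup\ [n+c,\infty).
$$
Let $\Qcal_k(X)$ be the sum of the eigenspaces attached to the first interval.
Then, for every presentation and for $k$ large,
$$
\dim\Qcal_k(X)=RR_0(M,L^k).
$$
\end{theo}

So the quantization of $X$ is the lowest Landau level of its regular stratum.
When the metric is induced from $M$, we show moreover that restricting
invariant quantum states to $Z$, and projecting, gives an isomorphism onto
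$\Qcal_k(X)$. As a consequence we answer the question of Meinrenken--Sjamaar,
with no condition on $k$.

\begin{theo}\label{theo:B}
Let $(M,K,L)$ and $(M',K',L')$ be as above. Suppose that there is an
isomorphism of reduced spaces $X\simeq X'$ under which $L_\reg$ and $L'_\reg$
are isomorphic as Hermitian line bundles with connection. Then
$RR_0(M,L^k)=RR_0(M',L'^k)$ for all $k\in\Z$. In particular, if $M$ and $M'$
are compact,
$$
[RR_K(M,L)]^K=[RR_{K'}(M',L')]^{K'}.
$$
\end{theo}

The last result needs no prequantization. A vector bundle $E$ on $X$ pulls
back to $Z$ and extends to an equivariant bundle $\tilde E$ near $Z$. The Chern
character is a rational isomorphism, so there is a unique class
$\Td(X)\in H_{\rm even}(X,\Q)$ such that
\begin{equation}\label{eq:Td}
\langle\ch(E),\Td(X)\rangle=RR_0(M,\tilde E)\qquad\text{for all }E.
\end{equation}
If $K$ acts freely on $Z$, it is the Poincar\'e dual of the usual Todd class.

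\begin{theo}\label{theo:C}
The class $\Td(X)$ depends only on $(X,C^\infty(X))$. If $M$ is compact and
the stabilizers of all points of $Z$ act trivially on $L$, so that $L$ descends
to a line bundle $L_0$ on $X$, then
$$
[RR_K(M,L)]^K=\big\langle e^{c_1(L_0)},\Td(X)\big\rangle.
$$
\end{theo}

By the shifting trick, these theorems apply to the multiplicities of all
irreducible representations of a connected group $K$.

\medskip

The proof has a geometric half and an analytic half. In Section \ref{sec:iso},
we show that an isomorphism of reduced spaces has a tangent map at every point,
and that this map is an isomorphism of K\"ahler cones for a suitable complex
structure on the symplectic slice. We deduce that the metrics induced by any
one presentation are uniformly dense among all admissible metrics. For
quotients by tori and polynomial isomorphisms, related rigidity results are due
to Herbig--Schwarz--Seaton \cite{HSS}.

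In Sections \ref{sec:lap} and \ref{sec:QR}, we prove Theorem \ref{theo:A} for
induced metrics, with a gap $c$ that does not depend on the metric. The method
is to rescale at the length $k^{-1/2}$ and to pass to a limit on a linear
quotient. The min-max principle then gives the general case. Theorems
\ref{theo:B} and \ref{theo:C} are deduced in Section \ref{sec:inv}.

The idea of quantizing by the low eigenvalues of $\nabla^*\nabla$ is due to
Guillemin--Uribe \cite{GU}, who treated compact manifolds; we follow
Ma--Marinescu \cite{MM} in comparing this operator with a Dirac operator. For
regular values, an asymptotic restriction isomorphism between kernels of Dirac
operators was obtained by Ma--Zhang \cite{MZ}. Peak sections go back to Tian
\cite{Ti}.

\section{Notations}

$\bullet$ We fix an invariant scalar product on $\kgot$. It gives a distance
$\dist$ on $K$, and an inclusion $\hgot^*\subset\kgot^*$ for each closed
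subgroup $H$. A strictly decreasing sequence of closed subgroups is finite, so
we may argue by induction on stabilizers.

$\bullet$ We put $\dim M=2\ell$. Our conventions are
$\iota(\xi_M)\Omega+d\langle\Phi,\xi\rangle=0$ and, on a prequantum bundle,
$\nabla^2=-i\Omega$ and $\Lcal(\xi)=\nabla_{\xi_M}+i\langle\Phi,\xi\rangle$.
We assume $n\geq1$. If $X$ is a point, then $0$ is a quasi-regular value and
the values of $RR_0$ are given in \cite{PV}.

$\bullet$ The letter $J$ denotes an invariant compatible almost complex
structure, and $g^M=\Omega(\cdot,J\cdot)$. We write $d$ for the distance of a
complete invariant metric equal to $g^M$ near $Z$, and also for the induced
distance on $M/K\supset X$.

$\bullet$ Let $\kappa$ be the Kirwan vector field, $\kappa(z)=\Phi(z)_M(z)$.
Near $Z$ it vanishes only on $Z$. For an equivariant bundle $F$ defined near
$Z$, the number $RR_0(M,F)$ is the invariant part of the index of the
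transversally elliptic symbol $\mathbf c(\nu-\kappa)$ on
$\bigwedge_JTM\otimes F$, over a small neighborhood of $Z$ \cite{PV}. It is
independent of $J$, and it depends additively on the class of $F|_Z$ in
equivariant $K$-theory.

$\bullet$ For two scalar products on a vector space, we put
$$
\delta(g,g')=\max_{v\neq0}\big|\log g'(v,v)-\log g(v,v)\big|.
$$
This is a distance whose balls are convex. It does not increase when we pass to
a subspace or to a quotient.

$\bullet$ A Laplacian $\Delta=\nabla^*\nabla$ is always given its Friedrichs
extension. Suppose that the metric is compatible with a symplectic form $\omega$
in dimension $2n$, and that the curvature is $-i\omega+\beta$. Then Stokes'
formula gives, on the form domain,
\begin{equation}\label{eq:BK}
\|\nabla s\|^2=2\|\nabla^{0,1}s\|^2+n\|s\|^2+O(\sup|\beta|)\,\|s\|^2 .
\end{equation}

\section{Reduced spaces}

\subsection{Linear quotients and charts}\label{sec:charts}

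Let $V$ be a unitary representation of a compact group $H$. Let $\Phi_V$ be its
quadratic moment map, and put $Z_V=\Phi_V^{-1}(0)$. We call $\Ccal=Z_V/H$ a
\emph{linear quotient}. We recall the following facts from \cite{KN,SL,Sj}.

The closure of every $H_\C$-orbit meets $Z_V$ in one $H$-orbit, which consists
of its points of minimal norm. This identifies $\Ccal$ homeomorphically with
the normal affine variety $V/\!\!/H_\C$. The open stratum $\Ccal_\reg$ is a
smooth Zariski open subset. The quotient metric $g_V$ on $\Ccal_\reg$ is
K\"ahler, and its K\"ahler form is the reduced symplectic form. Removing the
singular set does not disconnect a connected open subset of $\Ccal$.

Write $V=V^H\oplus W$ and $v=a+w$. Dilations, and translations by $V^H$, act on
$\Ccal$. The vectors $v$ and $iv$ are tangent to the strata and orthogonal to
$\hgot\cdot v$, so their length for $g_V$ is $|v|$. The Poisson bracket has
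rank $\dim V^H$ on $V^H$, and larger rank elsewhere. The regular points are
those of maximal rank.

Now let $z\in Z$ and $H=K_z$. Let $V$ be the \emph{slice} at $z$, that is, the
orthogonal of $\kgot\cdot z\oplus J(\kgot\cdot z)$ in $T_zM$. The local normal
form theorem (see \cite{SL}) identifies a tube around $K\cdot z$ with a
neighborhood of the zero section in
\begin{equation}\label{eq:tube}
K\times_H(\hgot^\perp\times V),\qquad \Phi[\gamma,\zeta,v]=\gamma\cdot(\zeta+\Phi_V(v)).
\end{equation}
The map $v\mapsto[1,0,v]$ is symplectic, and we can take its differential at
$0$ to be the inclusion of $V$. It induces an isomorphism of germs of reduced
spaces from $(\Ccal,0)$ to $(X,K\cdot z)$. Since $Z$ is compact, only finitely
many pairs $(V,H)$ occur up to isomorphism. They do not depend on $J$, because
two invariant compatible complex structures on $V$ are conjugate under
${\rm Sp}(V)^H$.

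\begin{defi}\label{def:adm}
A \emph{chart} at $x\in X$ is an isomorphism of germs of reduced spaces between
$(X,x)$ and a linear quotient $(\Ccal,0)$. A continuous Riemannian metric $g$
on $X_\reg$ is \emph{admissible} if every $x\in X$ has a chart in which
$\delta(g,g_V)(y)\to0$ when $y\to x$ in $X_\reg$.
\end{defi}

Taking $x$ regular, we see that an admissible metric is compatible with
$\omega$. So its volume form is the Liouville form.

Let $g_J$ be the quotient metric on $X_\reg$ \emph{induced} by $g^M$. It is
admissible, in the charts given by \eqref{eq:tube}. Indeed, we can first divide
by the directions $\hgot^\perp\cdot[1,0,v]$. This gives a smooth $H$-invariant
metric near $0$ in $V$, equal to the flat one at $0$. Then $g_J$ and $g_V$ are
obtained from these two metrics by the same restriction and the same quotient.

\subsection{Rescaling}\label{sec:rescaling}

A sequence of points may approach several strata at different speeds. The next
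proposition finds the linear model which is seen at a prescribed scale.

\begin{prop}\label{prop:blowup}
Let $\eps_j\to0$ and $d_j=\eps_j^{-1}d$. Let $z_j$ be a sequence in a compact
subset of $M$ such that
\begin{equation}\label{eq:near}
|\langle\Phi(z_j),\xi\rangle|\leq C\big(\eps_j|\xi\cdot z_j|+\eps_j^2|\xi|\big)
\qquad\text{for all }\xi\in\kgot.
\end{equation}
Pass to a subsequence and move each $z_j$ in its orbit. Then there exist a
closed subgroup $H$, a unitary $H$-module $V$, numbers $R_j\to\infty$, and
$H$-equivariant embeddings $\iota_j$ of the balls $B(R_j)\subset V$ in $M$,
with the following properties, where $o_j=\iota_j(0)$.
\begin{itemize}
\item[(a)] We have $\iota_j^*\Omega=\eps_j^2\Omega_V$,
$\Phi\circ\iota_j=\eps_j^2\Phi_V$ and $K_{\iota_j(v)}=H_v$. The map $\iota_j$
identifies $(Z_V\cap B(R_j))/H$ with an open subset of $X$, and $V$ is
isomorphic to the slice at $o_j$.
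\item[(b)] The distances $d_j(z_j,o_j)$ are bounded, and $o_j$ has a limit $o$.
Put $T=T_oM$. In normal coordinates at $o_j$ for $\eps_j^{-2}g^M$, the maps
$\iota_j$ converge smoothly to a unitary embedding $V\subset T$. The spaces
$\kgot\cdot o_j$ converge to a subspace $I$, and $T=V\oplus I\oplus JI$
orthogonally.
\item[(c)] We have $d_j(\gamma\cdot o_j,o_j)\geq R_j\,\dist(\gamma,H)$ for all
$\gamma\in K$.
\item[(d)] For each $R$ there is $R'$ such that, for $j$ large, the points of
$Z$ at $d_j$-distance at most $R$ from $K\cdot o_j$ lie in
$K\cdot\iota_j(B(R'))$.
\end{itemize}
\end{prop}

\begin{proof}
We will not use the compactness of $Z$. We may assume that $z_j\to z$. Then
$z\in Z$, and we argue by induction on $H_1=K_z$. Let $V_1$ be the slice at
$z$, and write $z_j=[1,\zeta_j,v_j]$ in the model \eqref{eq:tube}. Taking
$\xi\in\hgot_1^\perp$ in \eqref{eq:near}, we get $\zeta_j=O(\eps_j)$. Taking
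then $\xi\in\hgot_1$, we see that $v_j$ satisfies \eqref{eq:near} in $V_1$.
Write $v_j=a_j+w_j$, with $a_j\in V_1^{H_1}$ and $w_j\perp V_1^{H_1}$. Near $z$
we have
\begin{equation}\label{eq:disttube}
d\big([\gamma,0,v],[1,0,v']\big)\geq c\inf_{h\in H_1}\big(\dist(\gamma,h)+|hv-v'|\big).
\end{equation}

If $w_j=O(\eps_j)$, we take $(V,H)=(V_1,H_1)$, $R_j=\eps_j^{-1/2}$ and
$\iota_j(v)=[1,0,a_j+\eps_jv]$. Properties (a) and (b) are clear. Properties
(c) and (d) follow from \eqref{eq:disttube}.

Otherwise put $t_j=|w_j|$. We may assume that $\eps'_j=\eps_j/t_j\to0$. The
unit vectors $w_j/t_j$ satisfy \eqref{eq:near} at the scale $\eps'_j$ in the
Hamiltonian $H_1$-manifold $V_1$. The stabilizer of any limit point is a proper
subgroup of $H_1$. So the induction hypothesis provides $V$, $H$, $R'_j$ and
$\iota'_j$, and we may assume that $\eps_j'R'_j\leq1$. We put
$\iota_j=[1,0,a_j+t_j\iota'_j]$, on balls whose radii tend to infinity slowly
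enough. Then (a) is clear, and (b) holds with $I=\kgot\cdot z\oplus I'$. By
\eqref{eq:disttube},
$$
d(\gamma\cdot o_j,o_j)\geq c\inf_{h\in H_1}\big(\dist(\gamma,h)+\eps_jR'_j\,\dist(h,H)\big)
\geq c\,\eps_jR'_j\,\dist(\gamma,H),
$$
which gives (c). Finally (d) follows from \eqref{eq:disttube} and from property
(d) for $\iota'_j$.
\end{proof}

Let us see what becomes of the action of $K$ in the rescaled coordinates. By
(c), we have $\eps_j^{-1}|\xi\cdot o_j|\geq R_j|\xi|$ on $\hgot^\perp$. Suppose
that $\xi_j\in\hgot^\perp$ and $\eps_j^{-1}\xi_j\cdot o_j\to b\in I$. Then
$\xi_j\to0$, so all derivatives of the rescaled vector field tend to $0$. Hence
\begin{equation}\label{eq:transl}
\exp(\xi_j)\ \text{converges smoothly to the translation by }b.
\end{equation}
Conversely, suppose that $d_j(\gamma\cdot o_j,o_j)\leq R$. By (c),
$\gamma=\exp(\xi)h$ with $h\in H$, $\xi\in\hgot^\perp$ and $|\xi|\leq R/R_j$.
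The curve $\exp(t\xi)o_j$ has speed $|\xi\cdot o_j|$ and acceleration
$O(|\xi|\,|\xi\cdot o_j|)$. Therefore $\eps_j^{-1}|\xi\cdot o_j|\leq2R$ for $j$
large.

By \eqref{eq:transl}, the spaces $\hgot^\perp\cdot\iota_j(v)$ tend to $I$,
which is orthogonal to $V$. As in Section \ref{sec:charts}, we deduce that
$\iota_j^*(\eps_j^{-2}g_J)\to g_V$. The convergence is smooth on compact
subsets of $\Ccal_\reg$, and uniform for $\delta$ on bounded subsets.

\subsection{A Sobolev inequality}

In this subsection, $Y$ denotes one of the following spaces: $X$, with the
metric $kg_J$ ($k\geq1$) and the distance $\sqrt k\,d$; or a linear quotient,
with the metric $g_V$ and the distance of $V/H$. Balls are taken for these
distances, and integrals are taken over $Y_\reg$.

\begin{prop}\label{prop:sobolev}
The following hold, with constants independent of $k$.
\begin{itemize}
\item[(a)] We have $\|f\|_{2n/(2n-1)}\leq C(\|df\|_1+\|f\|_1)$ for all
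Lipschitz $f$ with compact support in $Y_\reg$.
\item[(b)] There are Lipschitz functions $0\leq\theta_i\leq1$, vanishing near
the singular set, such that $\theta_i\to1$ almost everywhere and $d\theta_i\to0$
in $L^2$ on every ball.
\item[(c)] The volume of a ball of radius $R$ is bounded by a polynomial in $R$.
\end{itemize}
\end{prop}

\begin{proof}
We first show, by induction on the stabilizer, that each point of a reduced
space has a neighborhood of finite volume on which (a) holds. It is enough to
consider a linear quotient $\Ccal$ with singular vertex. Write $v=a+w$, and let
$2e\geq2$ be the codimension of $V^H$ in $\Ccal$. The induction hypothesis
applies at all points of the compact set $\{|a|\leq1,\ 1/2\leq|w|\leq2\}$.
Cover $\{w\neq0\}$ by translates and dilates of this set, with bounded overlap,
and take a partition of unity with gradients $O(1/|w|)$. We find that bounded
sets have finite volume, and that
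$$
\|f\|_{2n/(2n-1)}\leq C\big(\|df\|_1+\|f/|w|\|_1\big).
$$
The unit vector field $w/|w|$ on $\Ccal_\reg$ has divergence $(2e-1)/|w|$.
Integration by parts gives $\|f/|w|\|_1\leq\|df\|_1$. This proves (a) on
$\Ccal$. A finite partition of unity gives (a) on $X$ for $k=1$, and the case
$k\geq1$ follows by scaling.

The set $\{|a|\leq1,\ |w|\leq t\}$ has volume $Ct^{2e}$. Logarithmic cutoffs in
$|w|$ then give functions equal to $1$ near a given compact subset of $V^H$,
with arbitrarily small $H^1$ norm. The singular set of $Y$ is covered by
countably many such compact subsets, taken in various charts. We choose
functions whose norms have a small sum, keep a locally finite subfamily which
still covers, and take one minus their maximum. This gives (b).

For (c), a covering argument in $M$ or in $V$ reduces us to bounding the
volumes of balls of radius $1$. Along a sequence with $k_j\to\infty$, the bound
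follows from Proposition \ref{prop:blowup} (a) and (d), with
$\eps_j=k_j^{-1/2}$. On a linear quotient, along a sequence of centers
$v_j\to\infty$, we apply the same proposition to $M=V$, $z_j=v_j/|v_j|$ and
$\eps_j=1/|v_j|$.
\end{proof}

By (b), a section with bounded support which is bounded together with its
covariant derivative belongs to the form domain of $\Delta$.

\section{Isomorphisms of reduced spaces}\label{sec:iso}

\subsection{The tangent map}\label{sec:tangent}

Let $\Ccal=Z_V/H$ and $\Ccal'=Z_{V'}/H'$ be linear quotients, and let
$\varphi:(\Ccal,0)\to(\Ccal',0)$ be an isomorphism of germs of reduced spaces.
Let $A=\bigoplus A_m$ be the graded Poisson algebra formed by the restrictions
to $Z_V$ of the real invariant polynomials. Put $q=|v|^2/2\in A_2$. We define
$A'$ and $q'$ in the same way.

The smooth function $\varphi^*q'$ is non negative and vanishes at $0$. The
linear part of an invariant extension is a linear form on $V^H\subset Z_V$, so
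it is zero. Hence $|\varphi(v)|\leq C|v|$. For $P\in A'_m$, we deduce that
$P\circ\varphi=O(|v|^m)$ on $Z_V$. Since $Z_V$ is a cone, the Taylor components
of degree $<m$ of any invariant extension of $P\circ\varphi$ vanish on $Z_V$.
We can therefore remove them from the extension. Let $\varphi_0^*P\in A_m$ be
the component of degree $m$.

Then $\varphi_0^*:A'\to A$ is a morphism of graded Poisson algebras. Applying
the same construction to $\varphi^{-1}$, we see that it is an isomorphism.
Invariant smooth functions are smooth functions of invariant polynomials
\cite{Sc}. So $\varphi_0^*$ comes from an isomorphism of reduced spaces
$$
\varphi_0:\Ccal\to\Ccal',\qquad\varphi_0(y)=\lim_{t\to0^+}t^{-1}\varphi(ty),
$$
which we call the \emph{tangent map} of $\varphi$.

\subsection{Rigidity of the K\"ahler cone}

By a \emph{Hermitian metric} on $V$ we mean here an $H$-invariant scalar
product compatible with the symplectic form. Each Hermitian metric $g$ has a
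quotient metric $\bar g$ on $\Ccal_\reg$.

\begin{lem}\label{lem:isometric}
For two Hermitian metrics $g_1,g_2$ on $V$, we have
$$
\delta(g_1,g_2)=\sup_{\Ccal_\reg}\delta(\bar g_1,\bar g_2)
=\sup_{v\in Z_V\setminus\{0\}}\big|\log g_2(v,v)-\log g_1(v,v)\big|.
$$
\end{lem}

\begin{proof}
The first term is at least the second. The second is at least the third, since
$\bar g_i(v,v)=g_i(v,v)$ at a regular point $v$, and regular points are dense.
Write $g_2=g_1(e^B\cdot,\cdot)$, where $e^B$ is symmetric, symplectic and
commutes with $H$. If $B\neq0$, the largest eigenvalue of $e^B$ is
$e^{\delta(g_1,g_2)}>1$. The corresponding eigenspace is isotropic and
$H$-stable, so $\Phi_V$ vanishes on it. Hence the third term is at least the
first.
\end{proof}

\begin{theo}\label{theo:rigid}
There is a Hermitian metric on $V$ for which
$\varphi_0:\Ccal_\reg\to\Ccal'_\reg$ is an isometry.
\end{theo}

\begin{proof}
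Let $Q$ be an invariant quadratic form on $V$ whose restriction is
$\varphi_0^*q'$. Its Hamiltonian flow $\gamma_t\in{\rm Sp}(V)^H$ induces a
$2\pi$-periodic flow on $\Ccal$. So $\gamma_{2\pi}$ preserves the function
$|v|^2$ on $Z_V$, and by Lemma \ref{lem:isometric} it is unitary. Thus $H$ and
the $\gamma_t$ lie in a compact subgroup of ${\rm Sp}(V)$. We replace the
Hermitian metric by one which is invariant under this subgroup. Now
$\{q,Q\}=0$, and $Q(v)=\frac12(Bv,v)$ for a Hermitian operator $B$ commuting
with $H$.

We claim that $Q\leq q$ on $Z_V$. The weights of the flow of $Q$ on
$A_m\otimes\C$ lie in $[-m,m]$, since this is true for $q'$ on
$A'_m\otimes\C$. Choose homogeneous generators $P_i$ of $\C[V]^H$, of degrees
$m_i$, such that $P_i(e^{tB}v)=e^{b_it}P_i(v)$. Their restrictions to $Z_V$ are
non zero, so $b_i\leq m_i$. Let $v\in Z_V$. All the $P_i$ are bounded on the
curve $e^{t(B-1)}v$, $t\geq0$. So the image of this curve in
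$V/\!\!/H_\C=\Ccal$ is bounded, which means that
$$
\inf_{\xi\in\hgot}\big|e^{i\xi+t(B-1)}v\big|^2\quad\text{is bounded for }t\geq0.
$$
On the other hand, $|e^Sv|^2\geq|v|^2+2(Sv,v)$ for any Hermitian operator $S$,
and $(i\xi v,v)=0$ because $\Phi_V(v)=0$. So this infimum is at least
$4t\,(Q(v)-q(v))$. The claim follows.

The element $(\varphi_0^{-1})^*q\in A_2'$ commutes with $q'$. By averaging over
the circle, it is the restriction of an invariant Hermitian form on $V'$. The
same argument, applied in $V'$, gives $q\leq Q$ on $Z_V$. Hence
$\varphi_0^*q'=q$, and $\varphi_0$ intertwines the two scalar circle actions.

The invariant holomorphic polynomials of degree $m$ are exactly the elements of
weight $m$ in $A_m\otimes\C$. So $\varphi_0$ is holomorphic. As it is also
symplectic, it is an isometry.
\end{proof}

\subsection{Distortion near the vertex}

Put $\delta(\varphi,y)=\delta(g_V,\varphi^*g_{V'})(y)$ and
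$\delta(\varphi_0)=\sup_y\delta(\varphi_0,y)$. We need to compare $\varphi$
with $\varphi_0$ uniformly up to the singular strata. We say that
$\varphi_j\to\varphi$ \emph{smoothly} if, for each smooth function $f$, there
are invariant extensions of the $f\circ\varphi_j$ which converge in $C^\infty$
to an extension of $f\circ\varphi$. By \cite{Sc}, it is enough to check this
for $f\in A'$.

\begin{lem}\label{lem:distortion}
Let $\varphi_j$ and $\varphi$ be isomorphisms of a neighborhood of $0$ in
$\Ccal$ onto open subsets of $\Ccal'$. Suppose that $\varphi(0)=0$ and that
$\varphi_j\to\varphi$ smoothly. If $y_j\to0$ in $\Ccal_\reg$, then
$\limsup\delta(\varphi_j,y_j)\leq\delta(\varphi_0)$.
\end{lem}

\begin{proof}
We argue by induction on $H$. If the vertex is regular, both cones are vector
spaces and the statement is clear. Otherwise represent $y_j$ by $a_j+w_j$, and
put $t_j=|w_j|>0$. Since $\varphi_j$ preserves the rank of the bracket,
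$a'_j=\varphi_j(a_j)$ belongs to $V'^{H'}$. Define
$$
\psi_j(y)=t_j^{-1}\big(\varphi_j(a_j+t_jy)-a'_j\big).
$$
Let $P\in A'_m$, and take convergent invariant extensions $f_j$ of the
functions $P(\varphi_j(\cdot)-a_j')$. By Section \ref{sec:tangent}, applied at
the point $a_j$, the Taylor components of $f_j$ at $a_j$ of degree $<m$ vanish
on $Z_V$. After removing them, Taylor's formula shows that
$t_j^{-m}f_j(a_j+t_jv)$ converges in $C^\infty$ to an extension of
$\varphi_0^*P$. Thus $\psi_j\to\varphi_0$ smoothly.

We have $\delta(\varphi_j,y_j)=\delta(\psi_j,w_j/t_j)$, and we may assume that
$w_j/t_j\to w$. The stabilizer of $w$ is a proper subgroup of $H$. Take the
charts \eqref{eq:tube} at $w$ and at $\varphi_0(w)$. In these charts $g_V$ and
$g_{V'}$ are asymptotic to the cone metrics. By induction,
$\limsup\delta(\psi_j,w_j/t_j)$ is at most the distortion of the tangent map of
$\varphi_0$ at $w$. On the regular part, this tangent map is a smooth limit of
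rescalings of $\varphi_0$. So its distortion is at most $\delta(\varphi_0)$.
\end{proof}

\subsection{Approximation by induced metrics}

\begin{theo}\label{theo:approx}
Let $g$ be an admissible metric, and let $(M,K)$ be any presentation of $X$.
Put $D(J)=\sup_{X_\reg}\delta(g,g_J)$. Then $D(J)$ is finite for every $J$, and
$\inf_JD(J)=0$.
\end{theo}

\begin{proof}
Fix $J$ and a point $z\in Z$, with image $x\in X$. Let $V$ be the slice at $z$,
and $g_0$ its Hermitian metric. Apply Theorem \ref{theo:rigid} and Lemma
\ref{lem:distortion} (with $\varphi_j=\varphi$) to the transition map from the
chart \eqref{eq:tube} to the chart of Definition \ref{def:adm}. We obtain a
Hermitian metric $g_1$ on $V$ such that $\delta(g,\bar g_1)\to0$ at $x$. We
also have $\delta(g_J,\bar g_0)\to0$ at $x$. Hence $\delta(g,g_J)$ is bounded
near $x$, and $D=D(J)$ is finite by compactness. We may suppose that $D>0$.

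The function $\delta(\bar g_0,\bar g_1)$ is invariant under dilations, so it is
bounded by $D$. By Lemma \ref{lem:isometric}, $g_1=g_0(e^B\cdot,\cdot)$ with
$\|B\|\leq D$, where $B$ is symmetric and anticommutes with $J$. Extend $B$ by
zero to $T_zM$. Then extend it near $K\cdot z$ to an invariant field of
symmetric operators anticommuting with $J$, of norm at most $2D$.

Fix $s\in(0,1)$ and $\eta>0$. The metric $g^M(e^{sB}\cdot,\cdot)$ is compatible
with $\Omega$. Its slice at $z$ is still $V$, with a Hermitian metric at
distance at most $(1-s)D$ from $g_1$. So the metric it induces is at distance
at most $(1-s)D+\eta$ from $g$ on a neighborhood of $x$. Cover $X$ by finitely
many such neighborhoods, with fields $B_i$. Put $\tilde B=\sum\chi_iB_i$, where
$(\chi_i)$ is an invariant partition of unity near $Z$. Let $\tilde J$
correspond to the metric $g^M(e^{s\tilde B}\cdot,\cdot)$.

Consider a point of $Z$ over $X_\reg$, and a symmetric operator $S$ with
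$\|S\|\leq1/4$. The metric induced by $g^M(e^S\cdot,\cdot)$ is obtained by
minimizing over the directions of the orbit. On a horizontal vector $u$, the
minimizer is $O(\|S\|\,|u|)$, and the minimum is
$$
|u|^2+g^M(Su,u)+O(\|S\|^2)|u|^2,
$$
with a universal constant. The main term is affine in $S$, and the balls of
$\delta$ are convex. Therefore, if $2sD\leq1/4$,
$$
D(\tilde J)\leq(1-s)D+\eta+Cs^2D^2 .
$$
Choose $s$ such that also $CsD\leq1/4$, and take $\eta=sD/4$. Then
$D(\tilde J)\leq(1-s/2)D$. We can repeat this step with the same $s$, and the
theorem follows.
\end{proof}

\section{Bochner Laplacians}\label{sec:lap}

\subsection{Two general estimates}

The first estimate follows the method of \cite{CGT,Si}.

\begin{lem}\label{lem:kernel}
Let $\Delta$ be the Laplacian of a Hermitian bundle with connection, on a
Riemannian manifold satisfying the inequality of Proposition
\ref{prop:sobolev} (a). Let $d$ be a distance bounded by the Riemannian
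distance. For $f\in C_c^\infty(\R)$, the kernel of $f(\Delta)$ satisfies
$$
|f(\Delta)(x,y)|\leq C\!\!\sup_{\lambda\in{\rm Spec}\,\Delta}\!\!(1+\lambda)^{N_0}|f(\lambda)|,
\qquad |f(\Delta)(x,y)|\leq C_{f,N}\,(1+d(x,y))^{-N}
$$
for all $N$. The constants depend on the manifold and the bundle only through
the dimension and the Sobolev constant.
\end{lem}

\begin{proof}
The Sobolev inequality bounds the scalar heat kernel by a power of $1/t$ for
$t\leq1$ \cite[Chapter 2]{Da}. By Kato's inequality, the same holds for
$e^{-t\Delta}$. So $(1+\Delta)^{-N_0/2}$ is bounded from $L^2$ to $L^\infty$
for some $N_0$. This gives the first estimate, for any rapidly decreasing $f$.

Let $R=d(x,y)\geq1$. Cutting the Fourier transform, write $f(t^2)=F_1(t)+F_2(t)$
with $F_1,F_2$ even, $\hat F_1$ supported in $(-R,R)$, and
$\sup(1+t^2)^{N_0}|F_2|\leq C_{f,N}R^{-N}$. The kernel of $F_1(\sqrt\Delta)$
vanishes at $(x,y)$, by finite propagation speed. The first estimate applies to
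$F_2(\sqrt\Delta)$.
\end{proof}

If balls have polynomial volume growth, $f(\Delta)$ is therefore bounded on
$L^\infty$. If the total volume is finite, the spectrum is discrete and the
eigensections are bounded.

\begin{lem}\label{lem:degiorgi}
Let $Y$ be as in Proposition \ref{prop:sobolev}. Let $u$ be a smooth section on
$Y_\reg$ with $|u|\leq1$ and $|\nabla^*\nabla u|\leq C_0$.
\begin{itemize}
\item[(a)] The $L^2$ norm of $\nabla u$ on a ball is bounded by a polynomial in
the radius.
\item[(b)] If $|u(y)|\geq1/2$, then $\int_{B(y,1)}|u|^2\geq c$, where $c>0$
depends only on $C_0$ and on the constants of Proposition \ref{prop:sobolev}.
\end{itemize}
\end{lem}

\begin{proof}
For (a), pair $\nabla^*\nabla u$ with $\chi^2\theta_i^2u$, where $\chi$ is a
cutoff function of the distance, and let $i\to\infty$. In the same way, the
functions $\theta_i$ allow us to integrate by parts across the singular set
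from now on.

Point (b) is De Giorgi's iteration. Kato's inequality gives $d^*d|u|\leq C_0$.
Put $t_m=(1-2^{-m})/4$, $r_m=(1+2^{-m})/2$ and
$U_m=\int_{B(y,r_m)}(|u|-t_m)_+^2$. Let $\chi$ be a cutoff between the radii
$r_{m+1}$ and $r_m$, and let $h=\chi\,(|u|-t_{m+1})_+$. The set $\{h>0\}$ has
volume at most $C^{m+1}U_m$. Testing Kato's inequality against $\chi h$ gives
$\|dh\|_2^2\leq C^{m+1}U_m$. The Sobolev inequality for $h^2$ and H\"older's
inequality then give $U_{m+1}\leq C^{m+1}U_m^{1+1/(2n)}$. If $U_0$ is small
enough, it follows that $U_m\to0$, so $|u(y)|\leq1/4$.
\end{proof}

\subsection{The linear model}

A \emph{model} is a triple $(V,H,\rho)$, where $V$ is a unitary $H$-module and
$\rho:H\to U(r)$ is a representation. We require $\rho$ to be trivial on the
identity component of $H$ and on the stabilizers of the regular points of
$Z_V$. We give $V\times\C^r$ the connection $d-\frac i2\Omega_V(v,\cdot)$. It
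descends to a holomorphic bundle on $\Ccal_\reg$, whose sections are the
$\rho$-equivariant functions. On this bundle,
$\nabla^*\nabla=2\bar\partial^*\bar\partial+n$.

A \emph{Gaussian state} is a section $\sigma=P(v)e^{-|v|^2/4}$, where $P$ is a
homogeneous $\rho$-equivariant holomorphic polynomial. If $\sigma\neq0$, its
restriction to $\Ccal_\reg$ is non zero. Indeed $|P|$ is $H_\C$-invariant, and
every orbit closure meets $Z_V$.

\begin{lem}\label{lem:liouville}
Let $u\neq0$ be a bounded solution of $\nabla^*\nabla u=nu$ on $\Ccal_\reg$.
Then there is a Gaussian state $\sigma$ such that
$\int_{\Ccal_\reg}\langle u,\sigma\rangle\neq0$.
\end{lem}

\begin{proof}
Let $\sigma$ be a non zero Fourier component of $u$, so that
$\sigma(e^{it}v)=e^{imt}\sigma(v)$. It is again a bounded solution. It is
enough to show that it is a Gaussian state.

We have $\nabla_{iv}\sigma=i(m-|v|^2/2)\sigma$. With $\chi=e^{-\eps|v|}$, this
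gives $|\nabla(\chi\sigma)|^2\geq(|v|^2/4-m)|\chi\sigma|^2$. Integration by
parts, which is justified by Lemma \ref{lem:degiorgi} (a), gives
$$
\|\nabla(\chi\sigma)\|^2=(n+\eps^2)\|\chi\sigma\|^2 .
$$
Letting $\eps\to0$, we first see that $\sigma\in L^2$. Then \eqref{eq:BK} shows
that $\bar\partial\sigma=0$.

Let $H_0=\ker\rho$, a subgroup of finite index. The function
$\sigma e^{|v|^2/4}$ is holomorphic on the preimage of $\Ccal_\reg$ in the
normal variety $V/\!\!/(H_0)_\C$, and it is bounded on bounded sets. By
Riemann's extension theorem, it comes from an entire function on $V$. As it has
weight $m$, this function is a homogeneous polynomial.
\end{proof}

\subsection{The localized index as a number of eigenvalues}

In view of Theorem \ref{theo:C}, we allow more general bundles than $L^k$.

\begin{defi}\label{def:family}
A \emph{quantizing family} is a sequence $F_k$ of equivariant Hermitian bundles
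of fixed rank $r$, with invariant Hermitian connections, on a fixed
neighborhood of $Z$, such that:
\begin{itemize}
\item the curvature is $-ik\Omega+\beta_k$, where $\beta_k$ is bounded together
with its covariant derivatives, uniformly in $k$;
\item $\Lcal(\xi)=\nabla_{\xi_M}+ik\langle\Phi,\xi\rangle$;
\item the stabilizers of the points lying over $X_\reg$ act trivially on the
fibers.
\end{itemize}
\end{defi}

We fix small invariant neighborhoods $M_1\Subset M_2\Subset U\Subset M$ of $Z$.
Here $U$ is open, $\kappa$ vanishes on $\overline U$ only along $Z$, and
$M_1,M_2$ are compact with smooth boundary. Let $\Delta_k^M$ be the operator
$k^{-1}\nabla^*\nabla$ on $F_k|_{M_1}$, with the Dirichlet condition.

\begin{prop}\label{prop:upstairs}
There is $c_0\in(0,1)$ such that, for $k$ large, the spectrum of $\Delta_k^M$
on invariant sections is contained in
$[\ell-o(1),\ell+o(1)]\cup[\ell+c_0,\infty)$. The space $\Hcal_k$ of invariant
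sections attached to the first interval has dimension $RR_0(M,F_k)$.
\end{prop}

\begin{proof}
Give $U$ a complete invariant metric equal to $g^M$ on $M_2$. Let $D$ be the
Dirac operator on $\bigwedge_JTM\otimes F_k$, and put
$D_f=D-if\mathbf c(\kappa)$, where $f\geq0$ is an invariant function.
Braverman \cite{Br} proved the following. If $f$ grows fast enough at infinity,
the invariant part of the $L^2$ kernel of $D_f$ is finite dimensional, and its
graded dimension is the invariant part of the index of the symbol
$\mathbf c(\nu-\kappa)$. So this graded dimension is $RR_0(M,F_k)$.

The growth condition says that $f^2|\kappa|^2$ dominates at infinity the other
terms of order zero in $D_f^2-D^2$. It does not depend on $k$, since $\Phi$ is
bounded on $U$. We take $f=0$ on $M_1$, and $f\geq1$ outside a compact subset
of the interior of $M_2$.

On invariant sections, the only term of $D_f^2-D^2$ which depends on $k$ is
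$2kf|\Phi|^2$. Thus $D_f^2\geq D^2+2kf|\Phi|^2-C$. On $M_2$, the Lichnerowicz
formula gives $D^2=\nabla^*\nabla-\ell k+2k\deg+O(1)$, where $\deg$ is the
exterior degree. Choose invariant functions with $\chi_1^2+\chi_2^2=1$, where
$\chi_1$ is supported in $M_2$ and $\chi_2$ in $\{f\geq1\}$. Let $s_+$ denote
the part of positive degree of an invariant section $s$. We obtain
\begin{equation}\label{eq:main}
\|D_fs\|^2+C'\|s\|^2\geq\Big(\|\nabla(\chi_1s)\|^2-(\ell k-C)\|\chi_1s\|^2\Big)
+2k\|\chi_1s_+\|^2+ck\|\chi_2s\|^2 .
\end{equation}
The term in parentheses is non negative, by \eqref{eq:BK}.

It follows that $D_f^2\geq c'k$ on odd invariant sections. So the invariant
kernel is even, of dimension $m_k=RR_0(M,F_k)$. The non zero spectra in even
and odd degrees agree, so the rest of the invariant spectrum of $D_f^2$ lies in
$[c'k,\infty)$. For sections of degree $0$ supported in $M_1$, we have
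$\|D_fs\|^2=\|\nabla s\|^2-(\ell k+O(1))\|s\|^2$. By the min-max principle,
$\Delta_k^M$ has at most $m_k$ invariant eigenvalues below $\ell+c'/2$, and
none below $\ell-C/k$.

Conversely, let $s$ be a unit vector in the invariant kernel. By
\eqref{eq:main}, the norms of $\chi_2s$ and $\chi_1s_+$ are $O(k^{-1/2})$, and
$\|\nabla(\chi_1s)\|^2\leq\ell k+O(1)$. Invariance gives
$k|\Phi|\,|\chi_1s|\leq C(|\nabla(\chi_1s)|+|s|)$. So the norm of $s$ outside
any fixed neighborhood of $Z$ is $O(k^{-1/2})$. Cut $s$ off inside $M_1$, and
take the part $s'$ of degree $0$. Then $\|s'\|=1-o(1)$ and
$\|\nabla s'\|\leq\sqrt{\ell k}+O(1)$. Hence at least $m_k$ invariant
eigenvalues lie below $\ell+o(1)$.
\end{proof}

\section{The $[Q,R]=0$ theorem}\label{sec:QR}

\subsection{Statement of the result}

A quantizing family descends to Hermitian bundles with connection on $X_\reg$.
For an admissible metric $g$, let $\Delta_k$ be the Laplacian of the $k$-th
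bundle for the metric $kg$. Theorem \ref{theo:A} is the case $F_k=L^k$ of the
following statement.

\begin{theo}\label{theo:main}
There is $c>0$, depending only on the slices of $M$ along $Z$ and on the rank
$r$, such that the following hold for every admissible metric and for $k$ large.
\begin{itemize}
\item The spectrum of $\Delta_k$ is discrete, and contained in
$[n-o(1),n+o(1)]\cup[n+c,\infty)$.
\item The space $\Qcal_k$ attached to the first interval has dimension
$RR_0(M,F_k)$.
\item Let $\Pi_k$ be the orthogonal projection on $\Qcal_k$. If $g=g_J$, the map
$s\mapsto\Pi_k(s|_Z)$ is an isomorphism from $\Hcal_k$ to $\Qcal_k$.
\end{itemize}
\end{theo}

We take $g=g_J$ until Section \ref{sec:general}.

\subsection{Peak sections}

Consider a sequence as in Proposition \ref{prop:blowup}, with
$\eps_j=k_j^{-1/2}$. As $\Phi(o_j)=0$, the identity component of $H$ acts
trivially on the fiber of $F_{k_j}$ at $o_j$. Along a subsequence, this fiber is
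therefore a fixed representation $\rho$. Then $(V,H,\rho)$ is a model, and only
finitely many models arise in this way.

We trivialize $F_{k_j}$ by radial parallel transport from $o_j$. In the
rescaled coordinates, the connections converge smoothly to
$d-\frac i2\Omega_T(t,\cdot)$. Let $\Delta^T$ be the Laplacian of this limit.
Its spectrum is $\{\ell,\ell+2,\dots\}$. In \eqref{eq:transl}, the function
$k_j\langle\Phi,\xi_j\rangle$ is the Hamiltonian of $\xi_j$ which vanishes at
$o_j$. So the action of $\exp(\xi_j)$ on sections converges to the magnetic
translation
$$
(b\cdot s)(t)=e^{\frac i2\Omega_T(b,t)}\,s(t-b).
$$

Fix $f\in C_c^\infty((\ell-c_0,\ell+c_0))$ equal to $1$ near $\ell$. Then
$f(\Delta^T)$ is the projection on holomorphic sections. For $k$ large,
$f(\Delta_k^M)$ restricts on invariant sections to the projection on $\Hcal_k$.
Lemma \ref{lem:kernel} applies to $(M_1,kg^M)$, uniformly in $k$. The
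decomposition used in its proof also shows that the kernels of
$f(\Delta_{k_j}^M)$ converge locally to the kernel of $f(\Delta^T)$.

\begin{lem}\label{lem:peak}
For each Gaussian state $\sigma$ of $(V,H,\rho)$, there are sections
$s_j\in\Hcal_{k_j}$ such that $\iota_j^*s_j\to\sigma$ locally uniformly, and
$|s_j|\leq C_N(1+d_j(\cdot,K\cdot o_j))^{-N}$ for all $N$.
\end{lem}

\begin{proof}
Extend $\sigma=P(v)e^{-|v|^2/4}$ to the holomorphic section
$\hat\sigma(t)=P(v)e^{-|t|^2/4}$ on $T$, where $v$ is the component of $t$ in
$V$. By Schur's lemma for $U(T)$, we have $\hat\sigma=f(\Delta^T)\tau$, where
$\tau$ is the product of $\hat\sigma$ by a radial function with compact
support. Transport $\tau$ to a section $\tau_j$ near $o_j$, and put
$\sigma_j=f(\Delta_{k_j}^M)\tau_j$. Then $\sigma_j\to\hat\sigma$, and
$|\sigma_j|\leq C_N(1+d_j(\cdot,o_j))^{-N}$.

Write the elements near $H$ as $\gamma=\exp(\xi)h$, with $\xi\in\hgot^\perp$,
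and put $b=\eps_j^{-1}\xi\cdot o_j$. Let $\mu_j$ be the Haar measure on $K$
which agrees with $db\,dh$ at $\xi=0$. Put
$$
s_j=\int_K\gamma\cdot\sigma_j\;d\mu_j(\gamma)\ \in\ \Hcal_{k_j}.
$$
By Section \ref{sec:rescaling}, the set $\{d_j(\gamma\cdot o_j,o_j)\leq2\}$ has
bounded measure. By left invariance and a covering argument, the measure of
$\{d_j(\gamma\cdot o_j,z)\leq R\}$ is bounded by a polynomial in $R$, uniformly
in $z$ and $j$. This gives the bound on $s_j$. It also allows us to pass to the
limit in the integral, which gives $s_j\to\int_Ib\cdot\hat\sigma\,db$. As
$\Omega_T(I,V)=0$, this limit equals $\sigma\int_Ie^{-|b|^2/4}db$ on $V$. We
divide by this constant.
\end{proof}

\begin{lem}\label{lem:limit}
Let $k_j\to\infty$ and $\lambda\in\R$. Let $u_j$ be smooth sections of
$F_{k_j}$ on $X_\reg$ with $\sup|u_j|=1$ and
$\sup|(k_j^{-1}\nabla^*\nabla-\lambda)u_j|\to0$.
\begin{itemize}
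\item[(a)] One of the models of $X$ carries a non zero bounded solution of
$\nabla^*\nabla u=\lambda u$.
\item[(b)] If $\lambda=n$ then, for infinitely many $j$, the section $u_j$ is
not orthogonal in $L^2(X_\reg)$ to the restriction of $\Hcal_{k_j}$.
\end{itemize}
Point (b) also holds for sections $u_j$ on a fixed model $(V,H,\rho)$, with
$k_j=1$, if $\Hcal_{k_j}$ is replaced by the space of rapidly decreasing
equivariant holomorphic sections on $V$.
\end{lem}

\begin{proof}
Choose $z_j\in Z$ over $X_\reg$ with $|u_j(z_j)|\geq1/2$, and apply Proposition
\ref{prop:blowup}. By interior elliptic estimates, a subsequence of
$\iota_j^*u_j$ converges locally uniformly on $\Ccal_\reg$ to a bounded
solution $u$. By Lemma \ref{lem:degiorgi} (b) and Proposition
\ref{prop:blowup} (d), the $L^2$ norm of $\iota_j^*u_j$ on a fixed ball of
$\Ccal$ is bounded below. This ball has finite volume, so $u\neq0$ by dominated
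convergence. This proves (a).

If $\lambda=n$, take $\sigma$ as in Lemma \ref{lem:liouville} and $s_j$ as in
Lemma \ref{lem:peak}. The decay of $s_j$ and Proposition \ref{prop:sobolev} (c)
give
$$
\int_{X_\reg}\langle u_j,s_j\rangle\ \longrightarrow\
\int_{\Ccal_\reg}\langle u,\sigma\rangle\neq0,
$$
where the left side is computed with the volume form of $k_jg_J$.

Consider finally a fixed model. If the points $z_j\in Z_V$ have a bounded
subsequence, the argument works with $\iota_j={\rm id}$ and $s_j=\sigma$.
Otherwise we dilate by $\eps_j=1/|z_j|$, and apply it to the Hamiltonian
$H$-manifold $M=V$ and the points $z_j/|z_j|$. In Lemma \ref{lem:peak} we then
use the Laplacian of the whole space $V$. So the sections $s_j$ are holomorphic
and rapidly decreasing.
\end{proof}

\subsection{The spectral gap}

\begin{prop}\label{prop:gapmodel}
For each model there is $c_1>0$ with the following property. If
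$0<|\lambda-n|\leq c_1$, every bounded solution of $\nabla^*\nabla u=\lambda u$
on $\Ccal_\reg$ is zero.
\end{prop}

\begin{proof}
Let $u$ be a bounded solution with $\lambda\neq n$, and let $s$ be a rapidly
decreasing equivariant holomorphic section on $V$. For $\chi$ Lipschitz with
compact support in $\Ccal_\reg$, we have
$$
(\lambda-n)\int\langle u,\chi s\rangle=2\int\langle\bar\partial u,\bar\partial\chi\otimes s\rangle .
$$
Take for $\chi$ the product of $\theta_i$ by a cutoff at radius $R$. Let
$i\to\infty$, and then $R\to\infty$. By Lemma \ref{lem:degiorgi} (a), the right
side tends to $0$. So $u$ is orthogonal to $s$. A sequence of non zero bounded
solutions with $\lambda_j\to n$, $\lambda_j\neq n$, would thus contradict the
last assertion of Lemma \ref{lem:limit}.
\end{proof}

Let $2c$ be the minimum of the constants $c_1$ over the finitely many models of
rank $r$ built on the slices of $M$ along $Z$. \emph{This number does not
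depend on $J$.}

By Lemma \ref{lem:kernel}, $\Delta_k$ has discrete spectrum and bounded
eigensections. By \eqref{eq:BK}, $\Delta_k\geq n-C/k$. Lemma \ref{lem:limit}
(a) and Proposition \ref{prop:gapmodel} show that, as $k\to\infty$, eigenvalues
cannot accumulate at a point of $(n,n+2c]$. This proves the first point of
Theorem \ref{theo:main} for $g_J$, with the gap $2c$.

\subsection{The restriction map}

For $k$ large we have $\Pi_k=h(\Delta_k)$, where $h\in C_c^\infty((n-c,n+c))$
is a fixed function equal to $1$ near $n$. By Lemma \ref{lem:kernel}, the
kernels of $\Pi_k$ and $(\Delta_k-n)\Pi_k$ decrease rapidly, uniformly in $k$.
The second kernel also tends uniformly to $0$. So $(\Delta_k-n)\Pi_k$ tends to
$0$ as an operator on $L^\infty$.

\medskip
\noindent{\bf Surjectivity.} Suppose that it fails along a sequence $k_j$. We
then have sections $u_j\in\Qcal_{k_j}$, with $\sup|u_j|=1$, which are
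orthogonal to the restriction of $\Hcal_{k_j}$. They satisfy
$\sup|(\Delta_{k_j}-n)u_j|\to0$. This contradicts Lemma \ref{lem:limit} (b).

\medskip
\noindent{\bf Injectivity.} Suppose that $s_j\in\Hcal_{k_j}$ satisfies
$\Pi_{k_j}(s_j|_Z)=0$ and $\sup_{M_1}|s_j|=|s_j(z_j)|=1$. We have
$s_j=f(\Delta^M_{k_j})s_j$, so $\Delta^M_{k_j}s_j$ is bounded by Lemma
\ref{lem:kernel}. The elliptic estimates for the Dirichlet problem, on balls of
radius $\eps_j=k_j^{-1/2}$, give $|\nabla s_j|\leq C/\eps_j$. By invariance,
$|\nabla_{\xi_M}s_j|=k_j|\langle\Phi,\xi\rangle|\,|s_j|$. So $z_j$ satisfies
\eqref{eq:near}, and Proposition \ref{prop:blowup} applies.

In the rescaled coordinates, a subsequence of $s_j$ converges to a bounded
section $s\neq0$ on $T$. We have $s=f(\Delta^T)s$, so $s$ is holomorphic. It is
$H$-equivariant, and invariant under the magnetic translations by $I$. If $s$
vanished on $V$, it would vanish on $V\oplus I$. Being holomorphic, it would
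then vanish on $T=V\oplus I\oplus JI$. So $s|_V$ has a non zero Fourier
component $\sigma$, which is a Gaussian state.

Let $\chi_R=\chi(|v|/R)$, where $0\leq\chi\leq1$ is a cutoff function equal to
$1$ near $0$. Use $\iota_j$ to transport $\chi_R\sigma$ to a section $\tau_j$
on $X_\reg$. It belongs to the form domain. Compute norms with the metric
$k_jg_J$. By the convergence of the metrics (Section \ref{sec:rescaling}) and
\eqref{eq:BK},
$$
\|\nabla\tau_j\|^2-n\|\tau_j\|^2\ \longrightarrow\
\int_{\Ccal_\reg}|d\chi_R|^2|\sigma|^2=O(R^{-2}).
$$
The gap gives $\limsup_j\|(1-\Pi_{k_j})\tau_j\|_2=O(R^{-1})$. For $j$ large,
both $\tau_j$ and $\Pi_{k_j}\tau_j$ are bounded by
$C_N(1+d_j(\cdot,K\cdot o_j))^{-N}$, with constants independent of $R$. Using
Proposition \ref{prop:sobolev} (c), we deduce that
$$
\limsup_j\|(1-\Pi_{k_j})\tau_j\|_1\longrightarrow0\qquad\text{as }R\to\infty.
$$
Now $s_j|_Z$ is bounded by $1$ and orthogonal to $\Pi_{k_j}\tau_j$. Hence
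$$
\int_{\Ccal_\reg}\chi_R|\sigma|^2=\lim_j\int_{X_\reg}\langle s_j,\tau_j\rangle
\leq\limsup_j\|(1-\Pi_{k_j})\tau_j\|_1 .
$$
Letting $R\to\infty$, we get $\sigma=0$ on $\Ccal_\reg$, a contradiction.

Together with Proposition \ref{prop:upstairs}, this proves Theorem
\ref{theo:main} for $g=g_J$.

\subsection{Admissible metrics}\label{sec:general}

Let $g$ be admissible, and let $\eta>0$. By Theorem \ref{theo:approx}, there is
$J$ such that $\delta(g,g_J)\leq\eta$ on $X_\reg$. The two metrics have the
same volume form, and their Dirichlet forms differ by a factor at most
$e^\eta$. By the min-max principle, the spectrum for $g$ is discrete, and the
$i$-th eigenvalues satisfy
$e^{-\eta}\leq\lambda_i(g)/\lambda_i(g_J)\leq e^\eta$.

Put $m_k=RR_0(M,F_k)$. As $k\to\infty$, the first $m_k$ eigenvalues for $g$
therefore lie in $[e^{-\eta}n-o(1),e^\eta n+o(1)]$, and the others are at least
$e^{-\eta}(n+2c)$. Since $\eta$ is arbitrary and $c$ does not depend on $J$,
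the proof of Theorem \ref{theo:main} is complete.\hfill$\Box$

\section{Independence of the presentation}\label{sec:inv}

Let $(M,K)$ and $(M',K')$ be two presentations of $X$. We apply Theorem
\ref{theo:main} to both, with the same admissible metric, and obtain the
following.

\begin{prop}\label{prop:compare}
Let $F_k$ and $F'_k$ be quantizing families on $M$ and $M'$ which induce
isomorphic Hermitian bundles with connection on $X_\reg$. Then
$RR_0(M,F_k)=RR_0(M',F'_k)$ for $k$ large.
\end{prop}

\subsection{Riemann--Roch numbers}

We prove Theorem \ref{theo:B}. By Proposition \ref{prop:compare}, the equality
holds for $k$ large. The stabilizers of the points of $Z$ act on $L$ through
finite groups of bounded order. So some power $L^p|_Z$ is the pull-back of a
line bundle $\Lambda$ on $X$. As $X$ is compact, $[\Lambda]-1$ is nilpotent in
$K^0(X)$. Hence, for each $i$, the function $t\mapsto RR_0(M,L^{i+pt})$ is a
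polynomial on $\Z$. The same holds for $M'$, and we can take the same $p$. Two
polynomials which agree for large $t$ are equal. This proves the equality for
all $k\in\Z$.\hfill$\Box$

\subsection{The Todd class}

We prove Theorem \ref{theo:C}. Its formula follows from \eqref{eq:Td}, so we
only have to show that the two presentations define the same class. We denote
these classes by $\Td_M$ and $\Td_{M'}$. The first step is to construct
matching quantizing families, without any integrality assumption.

The space $X$ is Whitney stratified \cite{SL}, hence triangulable. Let $(O_i)$
be the covering by the open stars of a fine triangulation. All its non empty
intersections are connected. On a tube \eqref{eq:tube}, the radial homotopy
provides an invariant primitive $\lambda$ of $\Omega$ with
$\lambda(\xi_M)=\langle\Phi,\xi\rangle$. It also shows that a closed basic
$1$-form on a tube is the differential of an invariant function. So, if the
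triangulation is fine enough, we have such primitives $\lambda_i$ near the
preimages of the $\overline{O_i}$, and invariant functions $h_{ij}=-h_{ji}$
with
$$
\lambda_i-\lambda_j=dh_{ij}.
$$
The constants $a_{ijl}=h_{ij}+h_{jl}+h_{li}$ form a real \v Cech cocycle. We
define $\lambda'_i$, $h'_{ij}$ and $a'_{ijl}$ on $M'$ in the same way. We may
assume that $\lambda_i$ and $\lambda_i'$ are both defined over a ball, centered
at the vertex of a chart, which contains $O_i$.

On the regular part of this ball, $\lambda_i-\lambda'_i$ is a closed form. It
is bounded for the cone metric, since the metrics induced by $M$ and $M'$ are
comparable by Theorem \ref{theo:approx}. Dilations shrink any loop to an
arbitrarily short one, so its periods vanish. Write
$\lambda_i-\lambda'_i=du_i$. The function $h_{ij}-h'_{ij}-u_i+u_j$ is locally
constant on the connected set $O_i\cap O_j\cap X_\reg$. Adding constants to the
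$h'_{ij}$, we may assume that it is zero. Then $a'=a$.

The cocycles with values in $2\pi\Z$ form a lattice in the finite dimensional
space of real cocycles. So there are bounded real cocycles $b^k$ such that
$ka-b^k$ takes values in $2\pi\Z$. Let $(\chi_i)$ be a partition of unity in
$C^\infty(X)$ subordinate to $(O_i)$. Extend it to invariant partitions of
unity near $Z$ and near $Z'$, and put
$$
e_{ij}^k=\sum_l\chi_l\,b^k_{ijl},\qquad\alpha_i^k=\sum_j\chi_j\,de^k_{ij}.
$$
Then $e^k_{ij}+e^k_{jl}+e^k_{li}=b^k_{ijl}$ and
$\alpha^k_i-\alpha^k_j=de^k_{ij}$. Hence the transition functions and
connections
$$
\exp\big(\sqrt{-1}\,(kh_{ij}-e^k_{ij})\big),\qquad d-\sqrt{-1}\,(k\lambda_i-\alpha_i^k)
$$
define an equivariant line bundle $L_k$ on a neighborhood of $Z$ which does not
depend on $k$. The forms $\alpha_i^k$ are basic and bounded in $C^\infty$, so
$L_k$ is a quantizing family. The same formulas define $L'_k$ on $M'$.

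The functions $\exp(\sqrt{-1}\,ku_i)$ identify $L_k$ and $L_k'$ on $X_\reg$,
together with their connections. Both bundles descend to $X$. They have the
same Chern class $c_k\in H^2(X,\Z)$, since it is determined by the cocycle
$ka-b^k$.

Now let $E$ be a vector bundle on $X$. We can realize it as the image of a
Hermitian projection with entries in $C^\infty(X)\otimes\C$. Extend this
projection invariantly near $Z$ and near $Z'$. We get bundles $\tilde E$ and
$\tilde E'$, which we equip with the projected trivial connections. Proposition
\ref{prop:compare} applies to $L_k\otimes\tilde E$ and $L'_k\otimes\tilde E'$.
For $k$ large, it gives
$$
\big\langle\ch(E)\,e^{c_k},\ \Td_M-\Td_{M'}\big\rangle=0 .
$$
Finitely many classes $\ch(E)$ span $H^{\rm even}(X,\Q)$, so one value of $k$
works for all $E$. Multiplication by $e^{c_k}$ is invertible. We conclude that
$\Td_M=\Td_{M'}$.\hfill$\Box$

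\end{document}
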